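# How commutative is a Moore spectrum?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for p ≥ k+2 the Moore spectrum 𝕊/pᵏ admits an Eₙ-ring structure if and only if n ≤ 2k−2. This doubles Burklund's range n ≤ k−1, which he suspected to be sharp at odd primes. We show that it is not sharp at any odd prime. We also show that 𝕊/2ᵏ is Eₙ for k ≥ n+o(n). The main tool is a multiplicative filtration of the sphere built from Bökstedt periodicity.

## 1. Introduction

Szymik [Sz] observes that ℤ → ℤ/p has no lift to a connective E∞-algebra over the sphere. A lift would be a Moore spectrum, and power operations rule this out. He studies the versal E∞-ring 𝕊//p instead. This leaves a basic question: how commutative can a lift of ℤ/pᵏ be?

Let N(p,k) be the largest n ≥ 0 such that 𝕊/pᵏ admits an Eₙ-ring structure. The best previous results are as follows.

* N(p,1) = 0. This is classical; see [A, Example 3.3].
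* Burklund [Bu] proved that N(p,k) ≥ k−1 for odd p, and that 𝕊/2ᵏ is Eₙ for k ≥ 3(n+1)/2. He suspected that the odd-primary bound is sharp, and that 3(n+1)/2 can be replaced by n+O(1).
* Hahn [Ha] proved that an $E_{2k}$-ring in which pᵏ = 0 is K(1)-acyclic. Hence N(p,k) ≤ 2k−1.

See [W] for a recent account. To my knowledge, no value of N(p,k) with k ≥ 2 was known.

**Theorem A.** *If p ≥ k+2, then N(p,k) = 2k−2.*

For example, when p ≥ 5 the spectrum 𝕊/p² is E₂ but not E₃, and 𝕊/p³ is E₄ but not E₅. The existence half is a special case of the next result.

**Theorem B.** *For every odd prime p and every k ≥ 1,*
$$N(p,k)\ \ge\ 2k-2\left\lceil \frac{(p+1)k+p}{p^2}\right\rceil .$$

In particular 𝕊/3⁶ is E₆. Together with Theorem A, this shows that Burklund's bound is not sharp at any odd prime.

**Theorem C.** *For every prime p,*
$$\liminf_{k\to\infty} N(p,k)/k\ \ge\ 2-2/p .$$
*In particular, 𝕊/2ᵏ is an Eₙ-ring for k ≥ n+o(n).*

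Theorem C gives the leading term of Burklund's 2-primary prediction, but not the error term O(1). We do not determine N(p,k) for k ≥ max(2, p−1). In particular, we do not decide whether 𝕊/4 is E₁.

**Method.** We use Burklund's obstruction theory, and his idea of filtering the sphere so that the obstruction groups vanish. He uses Adams-type filtrations. We instead descend twice and apply the double-speed Postnikov filtration, in the style of [HRW]. In the resulting filtration p has weight 1, and for large p a mod p class of weight w has degree at least about 2w. This is the source of the factor 2.

For non-existence, the same filtration shows that the p-th obstruction is independent of all earlier choices. We then compute it using Szymik's versal algebra.

**Conventions.** Spectra are p-local, 𝕊 is the p-complete sphere, H = H𝔽ₚ and q = 2p−2. A finite spectrum has *dimension ≤ d* if it has a p-local cell structure with cells of dimension ≤ d. Equivalently, its mod p homology vanishes above degree d. We write $\mathbb P=\bigoplus_r D_r$ for the free E∞-algebra functor.

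## 2. A filtration of the sphere

A filtered spectrum is a diagram $\cdots\to M^{w+1}\to M^w\to\cdots$. We call w the *weight*, and put $\mathrm{gr}^wM=M^w/M^{w+1}$ and $M(b)^w=M^{w-b}$.

Let $B_a=H^{\otimes(a+1)}$ be the usual cosimplicial E∞-ring. Let $B_{a,\bullet}$ be the Amitsur complex of the multiplication map $B_a\to H$:
$$B_{a,b}=H\otimes_{B_a}\cdots\otimes_{B_a}H\qquad(b+1\text{ factors}).$$
Define
$$F_a^w=\mathrm{Tot}_b\,\tau_{\ge 2w}B_{a,b},\qquad F^w=\mathrm{Tot}_a\,F_a^w .$$

The functor $\tau_{\ge2*}$ is lax symmetric monoidal, so $F_a$ and F are filtered E∞-rings. They are complete because limits commute. The fibre of $B_a\to H$ is 1-connective, so its Amitsur complex converges. Hence $F_a^w=B_a$ and $F^w=\mathbb S$ for w ≤ 0. Note that $F_0^w=0$ for w > 0.

**Lemma 2.1.** *The cosimplicial ring $\pi_*\mathrm{gr}F_\bullet$ is the cobar construction of a Hopf algebra Γ, graded by degree and weight. It has primitive elements*

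* *$\tau_i$ (i ≥ 0), of degree 2pⁱ−1 and weight pⁱ;*
* *$\xi_i$ (i ≥ 1), of degree 2pⁱ−2 and weight pⁱ.*

*Let $\Gamma_{i,j}$ be the span of the $\xi_i^{mp^j}$ with 0 ≤ m < p. Then, as a coalgebra,*
$$\Gamma\cong\bigotimes_{i\ge0}\Lambda(\tau_i)\otimes\bigotimes_{i\ge1,\ j\ge0}\Gamma_{i,j}.\tag{1}$$

*Proof.* We have $B_{1,1}=\mathrm{THH}(\mathbb F_p)$. Its homotopy is 𝔽ₚ[μ] with |μ| = 2, by Bökstedt [Bö]. Thus $\pi_*B_{1,\bullet}$ is the cobar construction of 𝔽ₚ[μ], where μ is primitive for degree reasons.

The equivalence $B_a\simeq B_1\otimes_H\cdots\otimes_HB_1$ gives
$$B_{a,b}\simeq B_{1,b}\otimes_H\cdots\otimes_HB_{1,b}.$$
All these rings are therefore even, and
$$\pi_{2w-s}\,\mathrm{gr}^wF_a=H^s(\pi_{2w}B_{a,\bullet}).$$
By the Künneth theorem, $\pi_*\mathrm{gr}F_a=\Gamma^{\otimes a}$, where
$$\Gamma=\pi_*\mathrm{gr}F_1=\mathrm{Cotor}_{\mathbb F_p[\mu]}(\mathbb F_p,\mathbb F_p).$$
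This identifies $\pi_*\mathrm{gr}F_\bullet$ as the cobar construction of a connected Hopf algebra Γ.

The dual of 𝔽ₚ[μ] is a tensor product of truncated polynomial algebras of height p. So for odd p we have Γ = Λ(τᵢ) ⊗ 𝔽ₚ[ξᵢ], with τᵢ in cohomological degree s = 1 and ξᵢ in s = 2. For p = 2 we have Γ = 𝔽₂[τᵢ], and we put $\xi_i=\tau_{i-1}^2$.

The coproduct preserves s = 2·weight − degree, and elements of positive weight have s ≥ 1. Hence the τᵢ are primitive, as are their squares when p = 2. For odd p, the reduced coproduct of ξᵢ could only contain terms $\tau_a\otimes\tau_b$ with $p^a+p^b=p^i$, and there are none. Multiplication now gives (1). ∎

For an F-module M, put $\mathsf HM=\pi_*\mathrm{gr}(F_0\otimes_FM)$. Then
$$\pi_*\mathrm{gr}(F_a\otimes_FM)=\Gamma^{\otimes a}\otimes\mathsf HM,$$
so $\mathsf H$ is a monoidal functor to Γ-comodules.

Call M *finite* if it is built from finitely many cells ΣᵃF(b). A finite M is complete and equals $\mathrm{Tot}(F_\bullet\otimes_FM)$. We obtain a spectral sequence
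$$\mathrm{Cotor}_\Gamma(\mathbb F_p,\mathsf HM)\Longrightarrow\pi_*\mathrm{gr}M.\tag{2}$$
It converges because the normalized cobar complex is finite in each weight. By completeness and this finiteness, $\pi_dM^w=0$ whenever the left side of (2) vanishes in degree d and in all weights ≥ w.

By (1), a basis of $\mathrm{Cotor}_\Gamma(\mathbb F_p,\mathbb F_p)$ is given by the monomials in the following classes, with each $h_{i,j}$ occurring at most once. The names are those of the May spectral sequence.

| class | factor of Γ | degree | weight |
|---|---|---|---|
| $v_i$ | $\Lambda(\tau_i)$ | $2p^i-2$ | $p^i$ |
| $h_{i,j}$ | $\Gamma_{i,j}$ | $2p^j(p^i-1)-1$ | $p^{i+j}$ |
| $b_{i,j}$ | $\Gamma_{i,j}$ | $2p^{j+1}(p^i-1)-2$ | $p^{i+j+1}$ |

If $\mathsf HM$ is the tensor product of some of the factors in (1), then the left side of (2) is obtained by omitting the classes belonging to those factors.

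Let $\alpha\in\pi_{q-1}\mathbb S$ be α₁ for odd p, and η for p = 2.

**Lemma 2.2.** *The elements p and α lift to $\tilde p\in\pi_0F^1$ and $\tilde\alpha\in\pi_{q-1}F^p$. As comodules,*
$$\mathsf H(F/\tilde p)\cong\Lambda(\tau_0),\qquad \mathsf H(F/\tilde\alpha)\cong\mathbb F_p\{1,\xi_1\}.$$
*Up to units, the images of these lifts in $\pi_*\mathrm{gr}F$ are $v_0$ and $h_{1,0}$.*

*Proof.* By (2), $\mathrm{gr}^wF\simeq H$ for 0 ≤ w < p. So F⁰/F¹ = H and F⁰/Fᵖ is discrete, and the lifts exist.

Let γ̃ be either lift, of degree d−1 and weight w. The module $F_0\otimes_FF/\tilde\gamma$ is free on 1 and a class t of degree d and weight w. The two cofaces of t differ by an element $z\in\pi_dF_1^w$.

The image of z in $\pi_d(H\otimes H)$ is the reduced Steenrod coaction on the top cell of 𝕊/γ. This is nonzero because γ has Hopf invariant one. In degree d, the algebra Γ is spanned by τ₀ or ξ₁ respectively, which has weight exactly w. Thus $\pi_dF_1^{w+1}=0$, and z has nonzero image in Γ.

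This identifies the comodules. They do not split, so γ̃ is nonzero in gr F. ∎

Put $M_k=F/\tilde p^{\,k}$. Thus $M_k^w$ is the cofibre of $\tilde p^{\,k}:F^{w-k}\to F^w$, and $M_k^0=\mathbb S/p^k$. Set
$$c=2-\frac2p-\frac2{p^2}.$$

**Proposition 2.3.** *We have $\pi_dM_k^w=0$ for d ≤ c(w−k+1)−1.*

*Proof.* For k = 1, the left side of (2) consists of the monomials not involving v₀. The ratios degree/weight of $v_i$, $h_{i,j}$ and $b_{i,j}$ are respectively
$$2-\frac2{p^i},\qquad 2-\frac2{p^i}-\frac1{p^{i+j}},\qquad 2-\frac2{p^i}-\frac2{p^{i+j+1}}.\tag{3}$$
For i ≥ 1 these are all at least c, except possibly for $h_{1,0}$. That class occurs at most once and has degree cp−1+2/p. So every monomial of weight w has degree greater than cw−1.

In general, $M_k$ is an iterated extension of the modules $M_1(a)$ with 0 ≤ a < k, and the claim follows. ∎

## 3. Obstruction theory

We recall Burklund's obstruction theory [Bu, §2], allowing a general graded base ring and a target algebra. Fix n ≥ 1. Graded objects are ℕ-graded, and their weights are written as subscripts.

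To *cone off* a map from T to an Eₙ-algebra means to take the pushout along Free(T) → Free(0). Put
$$T_r=\Sigma^{-n-1}\lim_{\mathrm{Conf}_r(\mathbb R^n)/\Sigma_r}(S^{n+1})^{\otimes r},\qquad X_r=\Sigma^{-1}T_r .$$

We use the following result, which describes the Eₙ-cells of the trivial square-zero algebra S⁰ ⊕ S¹.

**Burklund's resolution** [Bu, Lemma 2.3]. *There are graded Eₙ-algebras $Z^{(1)}\to Z^{(2)}\to\cdots$ with these properties:*

* *$Z^{(1)}$ is free on S¹ in weight 1;*
* *$Z^{(r)}$ is obtained from $Z^{(r-1)}$ by coning off $T_r$ in weight r;*
* *$Z^{(r)}$ vanishes in weights 2, …, r.*

In particular, the attaching map identifies $T_r$ with $Z^{(r-1)}_r$ for r ≥ 2.

### Stages

A *datum* (R,x,Q) consists of a graded E∞-ring R, an element x ∈ π₀R₁, and a graded Eₙ-R-algebra Q with a nullhomotopy of the image of x. Put
$$C=\mathrm{fib}(R/x\to Q).$$
When we work "over R" without mentioning Q, we mean Q = 0, so that C = R/x.

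We define *r-stages* inductively. They are Eₙ-R-algebras $A^{(r)}$ over Q, with identifications $R_0\otimes_RA^{(r)}\simeq R_0\otimes Z^{(r)}$. The 1-stage is obtained from R by coning off x.

Suppose $A^{(r-1)}$ is given. After applying $R_0\otimes_R-$, the cofibre of $R/x\to A^{(r-1)}$ vanishes in weights below r and is $R_0\otimes T_r$ in weight r. By induction on the weight, the same holds before applying this functor. So there is a cofibre sequence of R₀-modules
$$C_r\to\mathrm{fib}(A^{(r-1)}\to Q)_r\to R_0\otimes T_r.$$
Its boundary map defines the obstruction
$$\theta_r\in[X_r,C_r].$$

A nullhomotopy of $\theta_r$ is a lift of $T_r$ to the middle term. Coning off this lift gives an r-stage. When $\theta_r=0$, the homotopy classes of nullhomotopies form a torsor under $[T_r,C_r]$.

Stages, obstructions and these torsors are natural under base change along maps of data. Induction on r therefore gives the following lifting property.

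**(L)** *If a map of data induces equivalences on $C_2,\dots,C_r$, then every r-stage of the target is the base change of an r-stage of the source.*

Let 𝕊[ℏ] be the graded E∞-ring 𝕊[ℕ], which is 𝕊 in each weight. We equip it with x = pᵏℏ.

**Lemma 3.1.**

*(a) Suppose a datum (R,x,Q) has an infinite sequence of stages, and there is a graded E∞-map R → 𝕊[ℏ] sending x to pᵏℏ. Then 𝕊/pᵏ is an Eₙ-ring.*

*(b) If 𝕊/pᵏ is an Eₙ-ring, then there is an infinite sequence of stages over 𝕊[ℏ].*

*Proof.* (a) The colimit of the stages is an Eₙ-R-algebra with underlying module R/x. Forget the grading and base change along R → 𝕊[ℏ] → 𝕊, where ℏ ↦ 1.

(b) Let A be the given ring and take Q = A[ℏ]. The unit generates π₀A = ℤ/pᵏ, so any extension 𝕊/pᵏ → A of the unit is an equivalence. Hence $C_r=0$ for r ≥ 1, and all stages exist. Now forget the maps to Q. ∎

**Lemma 3.2.**

*(a) $X_r$ has dimension ≤ (n+1)(r−1)−1.*

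*(b) If p is odd and n is even, then $X_r$ has dimension ≤ (n+2/p)(r−1)−1.*

*(c) If n is odd and r < p, then $T_r\simeq S^{(n+1)(r-1)}$.*

*Proof.* The spectrum $X_r$ is finite, and
$$H_d(X_r;\mathbb F_p)\cong H^{(n+1)(r-1)-1-d}\big(\mathrm{Conf}_r(\mathbb R^n)/\Sigma_r;\ \mathrm{sgn}^{\otimes(n+1)}\big).$$
This gives (a). For the other parts we use F. Cohen's calculation [CLM, Part III]. For n odd and r < p, the unordered configuration space has the mod p homology of a point, which gives (c).

For (b), the sign-twisted homology, shifted up by r, is the weight r part of $H_*(\Omega^nS^{n+1};\mathbb F_p)$. This algebra is free graded-commutative on a class ι of degree 1 and weight 1, and on certain iterated operations applied to ι. Each operation multiplies the weight by p and takes degree d to degree at least pd+p−2.

So a generator of weight w ≥ p has degree at least (2−2/p)w. Since ι² = 0, a class of weight r has degree at least (2−2/p)(r−1)+1. The sign-twisted homology therefore vanishes below degree (1−2/p)(r−1), which gives (b). ∎

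## 4. Proof of Theorem B

Let p be odd, and let n be the even integer in Theorem B. Then
$$n+2/p\le ck.$$
We may assume n ≥ 2.

Let R be the graded E∞-ring with $R_i=F^{ki}$, and let $x=\tilde p^{\,k}$. The maps $F^{ki}\to F^0$ give an E∞-map R → 𝕊[ℏ] sending x to pᵏℏ. For r ≥ 1 we have $(R/x)_r=M_k^{kr}$.

By Lemma 3.2(b), $X_r$ has dimension at most ck(r−1)−1. By Proposition 2.3, $M_k^{kr}$ has no homotopy in degrees ≤ ck(r−1)+c−1. So every obstruction group $[X_r,M_k^{kr}]$ is zero, and Lemma 3.1(a) applies. ∎

If k ≤ p−2, then (p+1)k+p ≤ p²−2. So Theorem B gives N(p,k) ≥ 2k−2 in this case.

## 5. Non-existence

In this section p is odd, k < p and n = 2k−1. We prove two statements about (p−1)-stages over 𝕊[ℏ].

**Proposition 5.1.** *Some (p−1)-stage has $\theta_p\ne0$.*

**Proposition 5.2.** *All (p−1)-stages have the same obstruction $\theta_p$.*

Together they show that there is no p-stage. By Lemma 3.1(b), 𝕊/pᵏ is then not $E_{2k-1}$. This completes the proof of Theorem A.

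### 5.1. A nonzero obstruction

Let L be the p-localization of $\Sigma^\infty B\Sigma_p$. It has one cell in each dimension qj−1 and qj, for j ≥ 1. Let K be its (qk−1)-skeleton, and let $P(d):\Sigma^\infty_+B\Sigma_p\to\mathbb S$ be the total p-th power of an integer d ≥ 0.

**Lemma 5.3.** *The restriction of P(pᵏ) to K has nonzero image in [K, 𝕊/pᵏ].*

*Proof.* The class P(d) is represented by the Σₚ-set {1,…,d}ᵖ. As a Cₚ-set this has d fixed points and (dᵖ−d)/p free orbits. Let λ: L → 𝕊 be the reduced class of the Σₚ-set {1,…,p}. Since L is a retract of $\Sigma^\infty BC_p$, we get
$$P(p^k)|_L=(p^{kp-1}-p^{k-1})\lambda .$$

Let $J=L_{K(1)}\mathbb S$. In degrees 1, …, qk, its homotopy is ℤ/p in the degrees qj−1 and zero otherwise, because k < p. So J⁰(K) has order at most pᵏ. Moreover, restriction from the qk-skeleton of L to K is injective on J⁰.

The reduced K-theory of the qk-skeleton of $BC_p$ is $I/I^{k(p-1)+1}$, where I is the augmentation ideal of the representation ring [K]. The image of λ there is the regular representation minus p. Evaluating characters identifies I with (ζ−1)ℤ[ζ], for a primitive p-th root of unity ζ, and sends this element to −p. Its order modulo (ζ−1)pᵏ is pᵏ.

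Hence J⁰(K) is cyclic of order pᵏ, generated by λ. So P(pᵏ) is not divisible by pᵏ in J⁰(K), and therefore not in [K,𝕊]. ∎

*Proof of Proposition 5.1.* Let R = 𝕊[ℏ], and let W be obtained from R by coning off x as an E∞-algebra. This is the graded form of Szymik's versal algebra, for pᵏ in place of p. We have
$$R_0\otimes_RW=\mathbb S\otimes\mathbb P(S^1).$$
Since $D_r(S^1)=0$ for 1 < r < p, the map R/x → W is an equivalence in weights below p. The datum (R,x,W) therefore has a (p−1)-stage A → W, and this map is also an equivalence in weights below p.

We compute the cofibre of $A_p\to W_p$. It is unchanged by $R_0\otimes_R-$, so we may consider the map
$$\mathbb S\otimes Z^{(p-1)}\to\mathbb S\otimes\mathbb P(S^1).$$
Apply the n-fold bar construction. For a map of connected graded algebras that is an equivalence below weight p, each bar construction suspends the weight p cofibre once.

The reduced n-fold bar construction is the n-fold suspension of the Eₙ-indecomposables [BM]. For the source it vanishes in weight p, since all the cells have smaller weight. The n-fold bar construction of the target is $\mathbb S\otimes\mathbb P(S^{n+1})$. Thus
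$$\mathrm{cof}(A_p\to W_p)\simeq\mathbb S\otimes\Sigma^{-n}D_p(S^{2k}).$$
This spectrum is (qk+1)-connective, so $[K,A_p]\to[K,W_p]$ is injective.

Since x vanishes in the E∞-ring W, its total power P(x) = P(pᵏ)ℏᵖ vanishes in $W_p$. Hence $P(x)|_K$ vanishes in $A_p$. By Lemma 5.3 it does not vanish in $(R/x)_p=\mathbb S/p^k$.

So $(R/x)_p\to A_p$ is not split injective. This says that $\theta_p\neq0$ for A, regarded as a stage over R. ∎

### 5.2. Independence of choices

Write $M=M_k$.

**Lemma 5.4.** *Let 2 ≤ r ≤ p and d = 2k(r−1).*

*(a) The map $\pi_d\,\mathrm{gr}^{kr}F\to\pi_d\,\mathrm{gr}^{kr}M$ is surjective.*

*(b) The map $\pi_{d-1}M^{kr}\to\pi_{d-1}\mathrm{gr}^{kr}M$ is bijective.*

*(c) The map $\pi_dM^{kr}\to\pi_d(\mathbb S/p^k)$ is surjective.*

*(d) The spectra $M^{kp}$ and $\mathrm{gr}^{kp}M$ are (qk−1)-connective.*

*Proof.* Below degree pq−2, the only generators in the table are v₀, v₁ and $h=h_{1,0}$. They survive the multiplicative spectral sequence (2) for F, because there are no possible targets in their weights. So in degrees ≤ pq−4, a range which includes qk, we have
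$$\pi_*\mathrm{gr}F=\mathbb F_p[v_0,v_1]\otimes\Lambda(h),\qquad \pi_*\mathrm{gr}M=\mathbb F_p[v_0,v_1]/(v_0^k)\otimes\Lambda(h).$$
This proves (a). A class of gr M in degree qj or qj−1 with j < k has weight at most k−1+p(k−1), which is less than kp. This proves (d).

Now consider the spectral sequence of the filtered ring F, whose differential $d_i$ raises weight by i. The classes h and v₀h are permanent cycles, and h cannot be hit. Since $\pi_{q-1}\mathbb S=\mathbb Z/p$, the class v₀h must be hit, and the only possible source is v₁. After rescaling v₁, we get
$$d_1(v_0^av_1^j)=j\,v_0^{a+1}v_1^{j-1}h.$$
The same formula holds for M.

If q does not divide d, all the groups in (b) and (c) vanish. Otherwise d = qj with 1 ≤ j ≤ k < p, and kr = pj+k−j.

For (b), use the spectral sequence of $M^{kr}$, which consists of the weights ≥ kr. In degree d−1, only $v_0^{k-j}v_1^{j-1}h$ survives d₁. It is a permanent cycle and has weight exactly kr. This proves (b).

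For (c), use the spectral sequence of M⁰. In degree d, only $v_0^{k-1}v_1^j$ can survive d₁, and its weight is at least kr. This proves (c). ∎

*Proof of Proposition 5.2.* Put $R_i=F^{ki}$ and $G_i=\mathrm{gr}^{ki}F$, with $x=\tilde p^{\,k}$. There are maps of data
$$\mathbb S[\hbar]\longleftarrow R\longrightarrow G,$$
and G is an H-algebra. By Lemma 3.2(c), $T_r=S^{2k(r-1)}$ for r < p.

*Step 1: stages over G come from free algebras.* For 1 ≤ r < p, put
$$U^{(r)}=H\otimes\mathbb P(x,u_2,\dots,u_r).$$
Here x has degree 0 and weight 1, and $u_i$ has degree 2k(i−1) and weight i.

The module $U^{(1)}/x$ is H in weight 0 and vanishes in weights 1, …, p−1. The algebra $H\otimes\mathbb P(u_2,\dots,u_r)$ has even homotopy in weights ≤ p. Consequently:

(∗) $U^{(r)}/x$ has even homotopy in weights below p. In weight p, the map $U^{(1)}/x\to U^{(r)}/x$ is an isomorphism on odd homotopy.

We claim that for r < p, every r-stage over G is the base change of an r-stage over $U^{(r)}$, along an H-algebra map preserving x. This is clear for r = 1.

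Suppose an (r−1)-stage over G comes from $U^{(r-1)}$. By (∗), $\theta_r$ vanishes over $U^{(r-1)}$. Choose a nullhomotopy s there. Any nullhomotopy over G differs from s by an element of $\pi_{2k(r-1)}(G/x)_r$. By Lemma 5.4(a), this element lifts to $G_r$. Send $u_r$ to such a lift, and use the nullhomotopy $s+u_r$ over $U^{(r)}$.

This proves the claim. It also shows that $\theta_r$ always vanishes over G for r < p.

*Step 2: over G, the class $\theta_p$ is independent of the stage.* The spectrum $X_p$ has dimension ≤ qk−1. By Lemma 5.4(d), $(G/x)_p$ is a (qk−1)-connective H-module. So $\theta_p$ is determined by the induced homomorphism
$$H_{qk-1}(X_p;\mathbb F_p)\to\pi_{qk-1}(G/x)_p.$$

Lift the stage to $U^{(p-1)}$ by Step 1. By (∗), the inclusion $U^{(1)}\to U^{(p-1)}$ and the retraction $u_i\mapsto0$ induce inverse isomorphisms on $\pi_{qk-1}(-/x)_p$. So our homomorphism is the image of the one belonging to a (p−1)-stage over $U^{(1)}$.

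There is only one such stage, because $U^{(1)}/x$ vanishes in weights 2, …, p−1. The map $U^{(1)}\to G$ is determined by x. This proves Step 2.

*Step 3: passage to R and 𝕊[ℏ].* Let r < p. By Step 1 and Lemma 5.4(b), $\theta_r$ always vanishes over R. By Lemma 5.4(c), every nullhomotopy of its image over 𝕊[ℏ] lifts to R. By induction, every (p−1)-stage over 𝕊[ℏ] comes from R.

Finally, parts (b) and (d) of Lemma 5.4 give
$$[X_p,M^{kp}]=H^{qk-1}(X_p;\pi_{qk-1}M^{kp})\ \cong\ [X_p,\mathrm{gr}^{kp}M].$$
By Step 2, $\theta_p$ is independent of the stage over R, and hence over 𝕊[ℏ]. ∎

## 6. Proof of Theorem C

Now let p be any prime, and fix a real number c′ with 0 < c′ < 2−2/p. We first improve the slope in Proposition 2.3 to c′, at the cost of a bounded loss of weight. The argument follows Hopkins–Palmieri–Smith [HPS]. It is essential that the loss does not depend on k.

**Proposition 6.1.** *There is an integer e ≥ 1 with the following property. For all k ≥ 1, all w, and all finite X of dimension ≤ c′(w−k)−e, the map*
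$$[X,M_k^w]\to[X,M_k^{w-e}]$$
*is zero.*

*Proof.* Tensor products in this proof are over F. Choose j with $p^{-j-1}\le2-2/p-c'$.

Let E be obtained from F by coning off α̃ as an E₁-algebra. Its James filtration has quotients $\Sigma^{qi}F(pi)$ for i ≥ 0. We have $\mathsf HE=\mathbb F_p[t]$. By Lemma 2.2 and multiplicativity, this comodule is isomorphic to 𝔽ₚ[ξ₁] ⊂ Γ.

Let Y be the part of the James filtration with i < pʲ. Then
$$\mathsf H(Y\otimes M_1)\cong\Lambda(\tau_0)\otimes\Gamma_{1,0}\otimes\cdots\otimes\Gamma_{1,j-1}.$$
By (3), every generator belonging to the remaining factors of Γ has degree/weight at least c′. As in Proposition 2.3, it follows that
$$\pi_d(Y\otimes M_k)^w=0\quad\text{for }d\le c'(w-k).\tag{4}$$

Let V be the fibre of $F\to Y^\vee\otimes Y$. The underlying spectrum of Y is the p-completion of a finite spectrum with even cells, so it has nonzero rational homology. By the thick subcategory theorem [HS], it generates a thick subcategory containing 𝕊.

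On underlying 𝕊-modules, the objects on which some tensor power of V → F vanishes form a thick subcategory containing Y. So for some m, the map $V^{\otimes m}\to F$ is null on underlying 𝕊-modules. Since $V^{\otimes m}$ is finite, the composite
$$V^{\otimes m}\to F\to F(e)\tag{5}$$
with the structure map of the filtration is null for all large e.

For i < m, the cofibre of $V^{\otimes(i+1)}\to V^{\otimes i}$ is $V^{\otimes i}\otimes Y^\vee\otimes Y$. It is built from finitely many shifts of Y. By (4), we can choose e so large, independently of k, that
$$\pi_d(V^{\otimes i}\otimes Y^\vee\otimes Y\otimes M_k)^w=0\quad\text{for }i<m,\ \ d\le c'(w-k)-e.$$
Then every map $X\to M_k^w$ lifts to $(V^{\otimes m}\otimes M_k)^w$. By (5), it vanishes in $M_k^{w-e}$. ∎

We next build data that can absorb this loss at every stage. Call g: ℕ → ℕ *admissible* if
$$g(0)=0,\qquad g(a+b)\le g(a)+g(b),\qquad 0\le g(i+1)-g(i)\le k .$$
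For such g, put f(0) = k and f(i) = g(i−1)+k for i ≥ 1. Then f ≥ g and f(a+b) ≤ f(a)+g(b).

Define φ(i,m) = g(i) for m ≤ 0, and φ(i,m) = f(i) for m ≥ 1. This function is subadditive and nondecreasing in m. So $(i,m)\mapsto F^{\varphi(i,m)}$ is an E∞-ring, graded by i and filtered by m. Passing to gr⁰ gives a map of graded E∞-rings R → Q with
$$R_i=F^{g(i)},\qquad Q_i=F^{g(i)}/F^{f(i)} .$$

The element $\tilde p^{\,k}\in\pi_0F^{f(1)}$ gives an element x ∈ π₀R₁ together with a nullhomotopy in Q. We obtain a datum 𝒟(g) with
$$C_i=\mathrm{cof}\big(\tilde p^{\,k}:F^{g(i-1)}\to F^{f(i)}\big)=M_k^{\,g(i-1)+k}\qquad(i\ge1).\tag{6}$$
There is a map R → 𝕊[ℏ] sending x to pᵏℏ. An inequality g′ ≥ g of admissible functions gives a map 𝒟(g′) → 𝒟(g).

Take e as in Proposition 6.1, and suppose that
$$k\ge3e,\qquad n+1+e\le c'(k-2e).\tag{7}$$
Define
$$g(0)=0,\qquad g(i)=(k-2e)i+e\quad(i\ge1).$$
For r ≥ 2, let $g_r$ agree with g except that $g_r(r-1)=g(r-1)+e$. Since g(a)+g(b) = g(a+b)+e for a,b ≥ 1, all these functions are subadditive. Since k ≥ 3e, they are admissible.

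Consider any (r−1)-stage for 𝒟(g). By (6), the map $\mathcal D(g_r)\to\mathcal D(g)$ is an equivalence on $C_i$ for 1 ≤ i < r. By (L), the stage comes from $\mathcal D(g_r)$. So its obstruction $\theta_r$ lies in the image of
$$[X_r,M_k^w]\to[X_r,M_k^{w-e}],\qquad w=g(r-1)+e+k.$$
By (7),
$$c'(w-k)-e\ \ge\ c'(k-2e)(r-1)-e\ \ge\ (n+1)(r-1).$$
Lemma 3.2(a) and Proposition 6.1 now show that $\theta_r=0$.

Every stage therefore extends. By Lemma 3.1(a), 𝕊/pᵏ is an Eₙ-ring whenever (7) holds. Hence liminf N(p,k)/k ≥ c′. Letting c′ tend to 2−2/p proves Theorem C. ∎
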